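# Geometric optics at Lipschitz regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study high-frequency waves whose coefficients are only Lipschitz, with rays defined as Filippov solutions of Hamilton's equations. We prove propagation along rays for all path-differentiable coefficients, a class containing the piecewise $C^1$, the semiconvex and the Lipschitz semialgebraic ones. The result also holds when the coefficients are mollified at an arbitrary scale, which gives a propagation theorem for Colombeau wave front sets. We then decide whether geometric control implies observability for arbitrary Lipschitz metrics. It does on every closed surface. It fails, for a suitable metric, on every closed manifold of dimension at least three.

## 1. Introduction

### 1.1. The problem and previous results

Garetto and Hörmann [GH1] developed microlocal analysis in Colombeau algebras, a framework for equations with nonsmooth coefficients. Their propagation theorem assumes smooth coefficients. In [GH2] they ask whether generalized bicharacteristics still govern singularities when the coefficients are not smooth. There are answers for first-order equations [GO] and for model problems with jumps [DO].

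Outside the Colombeau setting, the best results known to me are the following.

- Sobolev wave front sets propagate for $C^{1,1}$ metrics [Sm]. Semiclassical measures solve the Liouville equation for $C^1$ potentials [LP]; see also [GW2].
- Burq, Dehman and Le Rousseau [BDL1, BDL2] proved that for $C^1$ metrics the support of a defect measure is a union of bicharacteristics. They deduced the geometric control theorem of [RT, BLR] for $C^1$ metrics and for perturbations of them that are small in Lipschitz norm. They describe the step from $C^1$ to Lipschitz as "more like an abyss" [BDL2].
- Below $C^1$ there are results for conical or conormal singularities [FGL, Ch, GW1], for non-concentrating data [AFFGP], in one dimension [FZ], and under multiplier conditions [EIMO].
- Observability can fail for Hölder coefficients [CZ]. It can also fail for smooth time-dependent potentials, through a failure of unique continuation [LLZ].

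This paper treats the Lipschitz case. Boundaries and discontinuous coefficients are not considered.

### 1.2. Rays

For a locally Lipschitz map $f$, let
$$\partial f(x)=\bigcap_{r>0}\overline{\operatorname{conv}}\,\big(\text{essential range of }\nabla f\text{ on }B(x,r)\big)$$
be its Clarke differential. It has compact convex values and is upper semicontinuous.

The map $f$ is **path-differentiable** if, for every Lipschitz curve $y(t)$, the set $\partial f(y(t))\dot y(t)$ is a single point for a.e. $t$. This notion comes from nonsmooth analysis [BM, BP]. The class contains continuous selections of finitely many $C^1$ functions, differences of convex functions, and locally Lipschitz semialgebraic functions. It is closed under composition.

Let $X\subset\mathbb R^n$ be open, and let $c=(c_{jl})_{0\le j,l\le n}$ be real, symmetric and locally Lipschitz on $X$. With the convention $\xi_0=1$, put
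$$p(x,\xi)=\sum c_{jl}(x)\xi_j\xi_l,\qquad 
\partial_xp(x,\xi)=\Big\{\sum\Lambda_{jl}\xi_j\xi_l:\Lambda\in\partial c(x)\Big\}.$$
A **bicharacteristic** is a locally Lipschitz solution of
$$\dot x=\partial_\xi p(x,\xi),\qquad -\dot\xi\in\partial_xp(x,\xi).$$
These are the Filippov solutions of Hamilton's equations, so the notion does not depend on coordinates. We repeatedly use the following standard fact [F]: for an upper semicontinuous differential inclusion with compact convex values, locally uniform limits of solutions are solutions.

For a Lipschitz Riemannian metric $g$, a **geodesic** is a bicharacteristic of $\frac12|\xi|_g^2$ contained in $\{|\xi|_g=1\}$, or its projection to the manifold (compare [St]). For $C^1$ metrics these are the usual unit speed geodesics.

### 1.3. Results

A sequence of real symmetric locally Lipschitz matrices $c^k$ is **admissible** if $c^k\to c$ locally uniformly and the following holds. For every $x$ and $\delta>0$, there is a neighbourhood of $x$ on which $\operatorname{dist}(\nabla c^k,\partial c(x))\le\delta$ a.e. for all large $k$.

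The constant sequence is admissible. By convexity of $\partial c(x)$, so are mollifications at any scales tending to zero. Here mollification means convolution with a nonnegative $C_c^\infty$ kernel, patched by a partition of unity on a manifold. Smooth functions of admissible sequences are admissible.

Let $h=h_k\to0$, $D=-i\partial$, $Z_0=1$, $Z_j=hD_j$, and
$$P_k=\sum Z_jc^k_{jl}Z_l .$$
We consider sequences satisfying
$$u_k,\ hDu_k\ \text{ bounded in }L^2_{\rm loc}(X),\qquad P_ku_k=o(h)\ \text{ in }L^2_{\rm loc}(X),\tag{1}$$
with a semiclassical measure $\mu$ (see [Z]). We impose one algebraic condition.

**(N)** If $\{p(x,\cdot)=0\}$ contains a line of direction $\zeta$, then $e\cdot\zeta\ne0$ for some constant vector $e$ with $e\cdot\nabla c\equiv0$.

Condition (N) holds for Helmholtz, Schrödinger and massive Klein–Gordon operators, whose characteristic sets contain no lines. It holds for wave operators with time-independent coefficients, with $e=\partial_t$.

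**Theorem 1 (propagation).** *Let $c$ be path-differentiable and satisfy (N), let $c^k$ be admissible, and assume (1). Then $\mu$ is supported in $\{p=0\}$, and there is a Borel function $F$, with $F(x,\xi)\in\partial_xp(x,\xi)$ $\mu$-a.e., such that*
$$\int(\partial_\xi p\cdot\partial_xa-F\cdot\partial_\xi a)\,d\mu=0\qquad\text{for all }a\in C_c^\infty(T^*X).$$
*The support of $\mu$ is a union of inextendible bicharacteristics.*

No transversality or non-concentration is assumed, and the mollification scale need not be related to the wavelength.

From now on $M$ is a smooth, closed, connected manifold with a Lipschitz metric $g$. Let $g_k$ be either $g$ or mollifications of $g$ at scales tending to zero. A **wave sequence** is a sequence
$$u_k(t)=\sum_{h\lambda\in[1/2,2]}e^{it\lambda}\phi_{k,\lambda},\qquad-\Delta_{g_k}\phi_{k,\lambda}=\lambda^2\phi_{k,\lambda},\qquad\|u_k(0)\|_{L^2(g_k)}=1.$$
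Any semiclassical measure $\mu$ of such a sequence lives on $\{\tau\in[\frac12,2]\}\subset T^*(\mathbb R\times M)$. Since $hDu_k$ is bounded, no mass escapes, and the $t$-marginal of $\mu$ is Lebesgue measure. Put $\iota(t,x,\tau,\xi)=(t,x,\tau,-\xi)$.

**Theorem 2 (waves).** *Let $\mu$ be the measure of a wave sequence, and let $(t_0,x_0,\tau,\tau\eta_0)\in\operatorname{supp}\mu$.*

*(a) If $g$ is path-differentiable, there is a geodesic $(x(s),\eta(s))_{s\in\mathbb R}$ starting at $(x_0,\eta_0)$ such that $(t_0-s,x(s),\tau,\tau\eta(s))\in\operatorname{supp}\mu$ for all $s$.*

*(b) If $\dim M=2$ and $g$ is any Lipschitz metric, there are a geodesic starting at $(x_0,\eta_0)$ and a 1-Lipschitz function $t(s)$ with $t(0)=t_0$ such that $(t(s),x(s),\tau,\tau\eta(s))\in\operatorname{supp}(\mu+\iota_*\mu)$ for all $s\in\mathbb R$.*

Part (b) allows a wave to scatter backwards along its ray.

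For $\omega\subset M$ open, the pair $(\omega,T)$ satisfies the **geometric control condition** (GCC) if every geodesic of length $T$ meets $\omega$. **Observability** is the estimate
$$\|\partial_tu(0)\|_{L^2}^2+\|\nabla u(0)\|_{L^2}^2\le C\int_0^T\!\!\int_\omega|\partial_tu|^2\tag{2}$$
for all finite energy solutions of $\partial_t^2u=\Delta_gu$.

**Theorem 3 (geometric control).** *Suppose that $\dim M=2$ or that $g$ is path-differentiable. If $(\omega,T)$ satisfies GCC, then (2) holds.*

**Theorem 4 (failure in dimension at least three).** *On every closed manifold of dimension $d\ge3$ there are a Lipschitz metric $g$ and a pair $(\omega,T)$ satisfying GCC such that (2) fails for every observation time. The metric is differentiable everywhere and smooth off a hypersurface. There are $\lambda_k\to\infty$ and smooth functions $\phi_k$ with*
$$\|\phi_k\|_{L^2}=1,\qquad\phi_k|_\omega=0,\qquad\|(\Delta_g+\lambda_k^2)\phi_k\|_{L^2}\le C\log^2\lambda_k .$$

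Thus, in the theorem of [BDL1], a continuous derivative cannot be replaced by a bounded one.

Finally we return to the setting of [GH1], and use its notation $\mathcal G$, $\mathcal G^\infty$ and $\mathrm{WF_g}$.

**Theorem 5 (Colombeau solutions).** *Let $g$ be path-differentiable. Let $g_\varepsilon$ be its mollification at a scale $\sigma_\varepsilon\to0$, where $1/\sigma_\varepsilon=O(\varepsilon^{-N})$ for some $N$. Let $u\in\mathcal G(\mathbb R\times M)$ solve the wave equation of $[(g_\varepsilon)]$. If $u$ is not $\mathcal G^\infty$ at some point near which $g$ is smooth, then $\mathrm{WF_g}(u)$ contains a complete null bicharacteristic of $g$.*

*In particular, under GCC, a solution that is $\mathcal G^\infty$ on $(0,T)\times\omega$ is $\mathcal G^\infty$ wherever $g$ is smooth.*

No slow scale assumption is made.

**Method.** In the limit $h\to0$, multiplication by $\nabla c^k$ becomes a bounded operator on $L^2(\mu)$. Its diagonal part is a classical force, and its off-diagonal part describes Bragg scattering. Path-differentiability makes the operator diagonal. On a surface, a bilinear estimate shows that it couples only equal or opposite momenta. In dimension three it can couple transversal beams and trap them.

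## 2. Curves from a continuity equation

We use Ambrosio's superposition principle [AGS, Theorem 8.2.1] in the following form. Let $\Sigma$ be a finite positive measure on Euclidean space, and let $B$ be a bounded Borel field with $\operatorname{div}(B\Sigma)=0$. Then there is a measure on integral curves of $B$, defined on $[-1,1]$, whose marginal at every time is $\Sigma$.

**Lemma 6.** *Let $\sigma\ge0$ be a Radon measure on an open set $O\subset\mathbb R^N$. Suppose that $\operatorname{div}(b\sigma)=r\sigma$, with $b$ and $r$ real, Borel and locally bounded.*

*(i) If $f$ is path-differentiable on $O$, then $\partial f(y)b(y)$ is a single point for $\sigma$-a.e. $y$.*

*(ii) Suppose $b(y)\in\mathcal F(y)$ $\sigma$-a.e., where $\mathcal F$ is upper semicontinuous with compact convex values. Then every point of $\operatorname{supp}\sigma$ is the value $y(0)$ of a solution $y:[-t_1,t_1]\to\operatorname{supp}\sigma$ of $\dot y\in\mathcal F(y)$. The time $t_1>0$ is locally uniform.*

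*Proof.* We remove the source by adding a variable, a device also used in [Smi]. Fix $y_0\in O$, and take $\chi\in C_c^\infty(O)$ equal to 1 near $y_0$. Take $\psi\in C_c^\infty(-2,2)$ with $\psi(s)=s$ on $[-1,1]$. Set
$$\Sigma=\sigma|_{\operatorname{supp}\chi}\otimes ds|_{[-2,2]},\qquad B=\big(\psi'(s)\chi b,\ -\psi(s)(\chi r+b\cdot\nabla\chi)\big).$$
Then $\operatorname{div}(B\Sigma)=0$, so the superposition principle applies. Almost every curve $(y(t),s(t))$ stays in $\operatorname{supp}\Sigma$ and solves $\dot y=\psi'(s)\chi(y)b(y)$.

Along each such curve, $\partial f(y)\dot y$ is a single point for a.e. $t$. This is a Borel condition on $(y,\dot y)$, by upper semicontinuity. By Fubini's theorem, $\partial f(y)\psi'(s)\chi(y)b(y)$ is a single point $\Sigma$-a.e. This proves (i) near $y_0$.

Curves starting near $(y_0,0)$ remain in $\{\chi=1,\ |s|<1\}$ for a fixed time $t_1$. By Fubini's theorem, almost all of them solve $\dot y\in\mathcal F(y)$ on $[-t_1,t_1]$. Their initial points are dense in $\operatorname{supp}\Sigma$ near $(y_0,0)$. Taking uniform limits proves (ii). ∎

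## 3. The force operator

In this section $c$ is any locally Lipschitz coefficient matrix, $c^k$ is admissible, and (1) holds. We write $u=u_k$ and $P=P_k$. Inner products are linear in the first argument.

**Localization.** Multiply $u$ by a cutoff, and the coefficients by a larger cutoff. For the wave operator, take the latter independent of $t$. Shrink $X$ to an open set where the first cutoff equals 1. We may then assume that:

- $u$ has fixed compact support, and $\int\langle\xi\rangle^2d\mu<\infty$;
- the $c^k$ are uniformly bounded and uniformly Lipschitz on $\mathbb R^n$, and unchanged near that support;
- $Pu=O(h)$ in $L^2(\mathbb R^n)$, and $Pu=o(h)$ in $L^2(X)$.

Let $\operatorname{Op}(a)=a(x,hD)$, where $a$ is smooth, bounded with all its derivatives, and compactly supported in $\xi$. Then
$$\langle\operatorname{Op}(a_1)u,\operatorname{Op}(a_2)u\rangle\to\int a_1\bar a_2\,d\mu .\tag{3}$$
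We can also pass to the limit in expressions containing undifferentiated coefficients, because $c^k\to c$ uniformly and $c$ is a uniform limit of smooth functions. In particular $\int ap\,d\mu=\lim\langle\operatorname{Op}(a)u,Pu\rangle=0$. Hence $\operatorname{supp}\mu\subset\{p=0\}$.

By (3), boundedness of $\nabla c^k$, and separability of $L^2(\mu)$, we can pass to a subsequence along which
$$\big\langle(\partial_mc^k_{jl})\operatorname{Op}(a_1)u,\operatorname{Op}(a_2)u\big\rangle\to\langle\Gamma^m_{jl}a_1,a_2\rangle_{L^2(\mu)}\tag{4}$$
for all $a_1,a_2$. Here the $\Gamma^m_{jl}$ are bounded self-adjoint operators on $L^2(\mu)$. We write $\Gamma$ for the whole array, and $v\cdot\Gamma_{jl}=\sum_m v_m\Gamma^m_{jl}$.

Let $\rho$ be the $x$-marginal of $\langle\xi\rangle^2\mu$, and disintegrate $\mu=\int\mu_x\,d\rho(x)$.

**Proposition 7.**

*(a) $\Gamma$ commutes with bounded Borel functions of $x$. It therefore decomposes into operators $\Gamma(x)$ on $L^2(\mu_x)$.*

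*(b) For $\rho$-a.e. $x$ and every unit vector $f\in L^2(\mu_x)$, we have $\langle\Gamma(x)f,f\rangle\in\partial c(x)$.*

*(c) For every ball $B$ in $\xi$-space, $[\xi_m,1_B\Gamma^{m'}1_B]=[\xi_{m'},1_B\Gamma^m1_B]$.*

*(d) Let $\varphi\in C_c^\infty(X)$ and $q\in C_c^\infty(\mathbb R^n)$ be real, and write $q(\xi)=\int\hat q(s)e^{is\cdot\xi}ds$. Let $\chi_L=\chi(\xi/L)$, where $\chi$ is a real cutoff equal to 1 near 0. Then*
$$\int q\,\partial_\xi p\cdot\nabla\varphi\,d\mu=\lim_{L\to\infty}\sum_{j,l}\int\!\!\int_0^1 i\hat q(s)\Big\langle(s\cdot\Gamma_{jl})\big(e^{i(1-\theta)s\cdot\xi}\xi_l\chi_L\big),\ \varphi e^{-i\theta s\cdot\xi}\xi_j\chi_L\Big\rangle d\theta\,ds.\tag{5}$$

*Proof.* (a) Commutation with smooth functions of $x$ follows from $\operatorname{Op}(\varphi a)=\varphi\operatorname{Op}(a)$. It extends to bounded Borel functions by strong limits. An operator commuting with $L^\infty(\rho)$ on $\int^\oplus L^2(\mu_x)\,d\rho$ is decomposable, by von Neumann's theorem.

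(b) Let $\ell$ be a real linear functional. Suppose that $\ell(\nabla c^k)\le C_0$ a.e. on an open set $U$, for all large $k$. Applying (3) and (4) to symbols supported over $U$ gives $\ell(\Gamma(x))\le C_0$ for a.e. $x\in U$. Let $\ell$ and $C_0$ be rational, and let $U$ range over a countable base. Admissibility then gives $\ell(\Gamma(x))\le\max_{\partial c(x)}\ell$ for all $\ell$, outside a single null set. This is (b), since $\partial c(x)$ is compact and convex.

(c) For $w_1,w_2\in H^1$ and a scalar Lipschitz function $f$,
$$\langle(\partial_{m'}f)w_1,D_mw_2\rangle-\langle(\partial_{m'}f)D_mw_1,w_2\rangle=i\int\partial_{m'}f\;\partial_m(w_1\bar w_2).$$
The right side is symmetric in $m$ and $m'$. Take $f=c^k_{jl}$ and $w_i=\operatorname{Op}(a_i)u$, multiply by $h$, and use (4). The resulting identity of forms extends by density to all functions with bounded $\xi$-support.

(d) Put $Q=q(hD)$, $A=\varphi Q$ and $u_j=Z_ju$, and set $\partial_0\varphi=0$. Both $\langle Au,Pu\rangle$ and $\langle Pu,A^*u\rangle$ are $o(h)$. Integrating by parts in $i/h$ times their difference gives
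$$o(1)=\sum_{j,l}\Big(\langle c^k_{jl}(\partial_l\varphi)Qu,u_j\rangle+\langle(\partial_j\varphi)Qc^k_{jl}u_l,u\rangle-\big\langle\tfrac ih[Q,c^k_{jl}]u_l,\varphi u_j\big\rangle\Big).$$
The sum of the first two terms converges to the left side of (5).

For the third term, let $T_s=e^{is\cdot hD}$, which is translation by $hs$. For Lipschitz $f$, the fundamental theorem of calculus gives the exact identity
$$\tfrac ih[Q,f]=\int\!\!\int_0^1i\hat q(s)\,T_{\theta s}\,(s\cdot\nabla f)\,T_{(1-\theta)s}\,d\theta\,ds.\tag{6}$$
In particular $\|[Q,f]\|=O(h)$ and $\|[\chi_L(hD),f]\|=O(h/L)$. For large $L$,
$$[Q,f](1-\chi_L(hD))=Q[\chi_L(hD),f].$$
By this identity and its adjoint, inserting $\chi_L(hD)$ on both sides of $\frac ih[Q,c^k_{jl}]$ costs $O(1/L)$. For fixed $L$, use (6), (4) and dominated convergence. Letting $L\to\infty$ proves (5). ∎

## 4. Proofs of Theorems 1 and 2(a)

Define the linear subspace
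$$E(x)=\{v\in\mathbb R^n:\ \partial c(x)v\text{ is a single point}\}.$$

**Step 1: the group velocities lie in $E(x)$.** By Proposition 7(a),
$$|\langle\Gamma f_1,\varphi f_2\rangle|\le C\big\||\varphi|^{1/2}f_1\big\|\,\big\||\varphi|^{1/2}f_2\big\|.$$
So the right side of (5) is bounded by $C_q\int|\varphi|\,d\rho$. The bounded field $b_q(x)=\int q\,\partial_\xi p\,d\mu_x$ therefore satisfies $\operatorname{div}(b_q\rho)=r_q\rho$ on $X$, with $r_q$ bounded.

Lemma 6(i) gives $b_q(x)\in E(x)$ for $\rho$-a.e. $x$. Let $q$ run through a countable dense family. Since $E(x)$ is a subspace, for a.e. $x\in X$ we obtain
$$\partial_\xi p(x,\xi)\in E(x)\qquad\text{for all }\xi\in\operatorname{supp}\mu_x.\tag{7}$$

**Step 2: $\Gamma$ is a multiplication operator.** Fix $x$ such that (7) holds, $\operatorname{supp}\mu_x\subset\{p(x,\cdot)=0\}$, Proposition 7(b) holds, and Proposition 7(c) holds in the fibre for closed balls of integer radius centred at 0. Almost every $x$ qualifies.

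For $v\in E(x)$, the numerical range of $v\cdot\Gamma_{jl}(x)$ is a single point, so this operator is a scalar. Proposition 7(c) then gives
$$[v\cdot\xi,\,1_B\Gamma^m(x)1_B]=[\xi_m,\,1_B(v\cdot\Gamma(x))1_B]=0.\tag{8}$$

The functions $v\cdot\xi$, for $v\in E(x)$, separate the points of $\operatorname{supp}\mu_x$. Indeed, let $\xi\neq\eta$ belong to this support, and suppose that $v=\partial_\xi p(x,\xi)$ does not separate them. The quadratic polynomial $s\mapsto p(x,\xi+s(\eta-\xi))$ then has a double zero at 0 and a zero at 1, so it vanishes identically. Condition (N) supplies a separating vector $e$, and $e\in E(x)$ because $\partial c(x)e=\{0\}$.

By (8) and the Stone–Weierstrass theorem, $1_B\Gamma(x)1_B$ commutes with all continuous functions of $\xi$, hence with all bounded Borel functions. Let $B$ increase. It follows that, over $X$, $\Gamma$ commutes with $L^\infty(\mu)$. So it is multiplication by a bounded function $\gamma(x,\xi)$. Proposition 7(b) gives $\gamma(x,\xi)\in\partial c(x)$ a.e.

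**Step 3: conclusion.** Put $F=\sum\gamma_{jl}\xi_j\xi_l\in\partial_xp$. The right side of (5) is now $\int\varphi\,F\cdot\nabla q\,d\mu$. This is the asserted equation for $a=\varphi q$, and such products span a dense space of test functions.

The locally defined forces can be patched by a partition of unity in $x$, since $\partial_xp$ is convex. Lemma 6(ii) and concatenation give the statement about the support. This proves Theorem 1. ∎

**Proof of Theorem 2(a).** In a chart put $\kappa=\sqrt{\det g}$ and $G=\kappa g^{-1}$. A wave sequence satisfies (1) in the variables $(t,x)$, with
$$p=G\xi\cdot\xi-\kappa\tau^2=\kappa(|\xi|_g^2-\tau^2).$$
Using Lebesgue measure in the chart changes $\mu$ by a positive continuous factor, which does not affect its support.

On $\{p=0\}$ we have $\partial_xp=\kappa\,\partial_x|\xi|_g^2$. Divide the bicharacteristic equations by $2\kappa\tau$, and put $\eta=\xi/\tau$. Then $(x,\eta)$ is a geodesic, $\dot t=-1$ and $\dot\tau=0$. Theorem 1 applies in each chart. The existence times in Lemma 6 are uniform on compact sets, so the local curves concatenate to a complete one. ∎

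## 5. Surfaces: proof of Theorem 2(b)

We keep the localization of Section 3, with base variables $(t,x)\in\mathbb R\times\mathbb R^2$. The coefficients $c^k$ consist of $G^k$ and $-\kappa^k$. They are independent of $t$, and $\nabla c^k\to\nabla c$ in $L^2(\mathbb R^2)$. The measure $\mu$ has compact support in $\{|\xi|_g=\tau\in[\frac12,2]\}$, so the cutoffs $1_B$ and $\chi_L$ can be omitted.

### 5.1. A bilinear estimate

**Lemma 8.** *Let $x_0$ lie in the spatial projection of $\operatorname{supp}\mu$, and let $\xi^1,\xi^2\in\mathbb R^2$ be linearly independent. For sufficiently small $\delta>0$ the following holds. Let $\varphi_i(t,x)$ and $q_i(\tau,\xi)$ be test functions supported in $\{|x-x_0|<\delta\}$ and $\{|\xi-\xi^i|<\delta\}$ respectively. Put*
$$w_i=q_i(hD)(\varphi_iu),\qquad n_i(x)=\int|w_i|^2dt.$$
*Then $\int n_1n_2\,dx$ stays bounded as $k\to\infty$.*

*Proof.* In this proof only, compose the coefficients with the nearest-point projection onto $\bar B(x_0,\delta)$. This leaves $P(\varphi_iu)=O(h)$ unchanged. For large $k$ it gives $|G^k-G(x_0)|\le C\delta$ on all of $\mathbb R^2$. Constants denoted by $C$ are independent of $\delta$ and $k$.

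*Currents.* We have $[P,Q]=\sum Z_j[c^k_{jl},Q]Z_l$ and
$$Z_j[c^k_{jl},Q]=[Z_j,c^k_{jl}]Q+[c^k_{jl},Z_jQ].$$
By (6), therefore, $Pw_i=O(h)$ in $L^2$. The currents
$$J_i(x)=\operatorname{Re}\int\bar w_i\,G^khD_xw_i\,dt$$
satisfy $\operatorname{div}J_i=-h^{-1}\operatorname{Im}\int\bar w_iPw_i\,dt$. This is bounded in $L^1(\mathbb R^2)$.

*Averaged currents point in fixed directions.* Put
$$\mathcal K(x)=(\delta/h)^{2}(1+\delta|x|/h)^{-3},\qquad e_i=\mathcal K*n_i.$$
Choose a cutoff $\psi$ equal to 1 on the unit ball, so that $w_i=\psi((hD_x-\xi^i)/\delta)w_i$. Both $w_i$ and $\delta^{-1}(hD_x-\xi^i)w_i$ are then convolutions in $x$ of $w_i$ with kernels bounded by $C\mathcal K$. The Cauchy–Schwarz inequality gives
$$n_i\le Ce_i,\qquad\int|(hD_x-\xi^i)w_i|^2dt\le C\delta^2e_i .$$
With $v_i=G(x_0)\xi^i$, it follows that $|J_i-n_iv_i|\le C\delta e_i$. Since $\mathcal K*\mathcal K\le C\mathcal K$,
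$$|\mathcal K*J_i-e_iv_i|\le C\delta e_i\qquad\text{everywhere.}$$

Choose linear coordinates $(r,y)$ in which $v_1=(1,-1)$ and $v_2=(1,1)$. Write $\mathcal K*J_i=(\alpha_i,\beta_i)\in W^{1,1}(\mathbb R^2)$, and let $d_i$ be its divergence. For small $\delta$,
$$\alpha_i\ge0,\qquad\alpha_1\beta_2-\beta_1\alpha_2\ge e_1e_2.$$
The $d_i$ are bounded in $L^1$. Integrating the divergence over a half-plane gives $\int\alpha_i(r,y)\,dy\le\|d_i\|_{L^1}$ for every $r$.

*Interaction.* We use a functional of Glimm's type [Gl]:
$$I(r)=\iint_{y<y'}\alpha_1(r,y)\alpha_2(r,y')\,dy\,dy'.$$
It is absolutely continuous and tends to zero at $\pm\infty$. Since $\partial_r\alpha_i=d_i-\partial_y\beta_i$,
$$I'(r)=\int(\alpha_1\beta_2-\beta_1\alpha_2)\,dy+\iint_{y<y'}\big(d_1(r,y)\alpha_2(r,y')+\alpha_1(r,y)d_2(r,y')\big)\,dy\,dy'.$$
Integrating in $r$ gives $\int e_1e_2\le2\|d_1\|_{L^1}\|d_2\|_{L^1}$. Since $n_i\le Ce_i$, the lemma follows. ∎

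Take $\delta$ also so small that $q_1q_2=0$. By the lemma, $\Phi_k(x)=\int w_1\bar w_2\,dt$ is bounded in $L^2(\mathbb R^2)$. By (3) it tends to zero in distributions, hence weakly in $L^2$. Since $\nabla c^k$ converges strongly in $L^2$,
$$\langle\Gamma(\varphi_1q_1),\varphi_2q_2\rangle=\lim\int\nabla c^k\,\Phi_k\,dx=0.\tag{9}$$

### 5.2. Only equal or opposite momenta are coupled

Let $z_1,z_2\in\operatorname{supp}\mu$ with $z_2\notin\{z_1,\iota z_1\}$. We claim that they have neighbourhoods $U_1,U_2$ with $1_{U_2}\Gamma1_{U_1}=0$. There are three cases.

- If their base points differ, use Proposition 7(a).
- If their $\tau$-coordinates differ, note that the time component of $\Gamma$ is zero. Proposition 7(c) then shows that $\Gamma$ commutes with $\tau$.
- Otherwise their $\xi$-coordinates have equal length and are neither equal nor opposite, so they are linearly independent. Use (9) and density.

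By compactness, $1_{S_2}\Gamma1_{S_1}=0$ for disjoint compact $\iota$-invariant sets $S_1,S_2$. By inner regularity, $\Gamma$ commutes with all bounded $\iota$-invariant Borel functions.

Put $\nu=\mu+\iota_*\mu$ and $\vartheta=d\mu/d\nu$. Choose a Borel fundamental domain $S$ for $\iota$ in $\{\xi\ne0\}$. The map $f\mapsto\sqrt\vartheta f$ embeds $L^2(\mu)$ isometrically in $L^2(\nu)=L^2(S,\nu;\mathbb C^2)$. Extend $\Gamma$ by zero on the orthogonal complement. The extension commutes with $L^\infty(S)$, so it is multiplication by a bounded $2\times2$ matrix function. Thus there are bounded functions $\gamma,\gamma'$ with
$$\langle\Gamma f_1,f_2\rangle=\int\gamma\,f_1\bar f_2\,d\mu+\int\gamma'\,(f_1\circ\iota)\,\bar f_2\,d\nu.\tag{10}$$

Testing Proposition 7(b) on functions supported in $S$, or in $\iota S$, gives $\gamma\in\partial c(x)$ $\mu$-a.e. Proposition 7(c) gives $\xi_1\gamma'^{\,2}=\xi_2\gamma'^{\,1}$ for the two spatial components of $\gamma'$. Since $|\xi|$ is bounded below on $\operatorname{supp}\nu$, we can write $\gamma'_{jl}=\gamma''_{jl}\,\xi$ with bounded scalars $\gamma''_{jl}$.

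### 5.3. Transport

Insert (10) into (5), with $a=\varphi q$. As before, the first term of (10) contributes $\int F\cdot\partial_\xi a\,d\mu$ with $F\in\partial_xp$. In the second term, integration in $s$ and $\theta$ produces
$$\int_0^1\xi\cdot(\partial_\xi q)\big(\tau,(2\theta-1)\xi\big)\,d\theta=\tfrac12\big(q(\tau,\xi)-q(\tau,-\xi)\big).$$
Its contribution is therefore $\int(a-a\circ\iota)\,r_0\,d\nu$, where $r_0$ is bounded and independent of $a$. Since $\nu$ is $\iota$-invariant, taking real parts gives, over $X$,
$$\operatorname{div}_{t,x,\tau,\xi}\big((-2\kappa\tau,\,2G\xi,\,0,\,-F)\,\mu\big)=r\nu$$
with $r$ bounded. Pushing this equation forward by $\iota$ gives
$$\operatorname{div}\big((-2\kappa\tau,\,-2G\xi,\,0,\,F\circ\iota)\,\iota_*\mu\big)=(r\circ\iota)\,\nu .$$
Subtracting, we obtain $\operatorname{div}(b\nu)=(r-r\circ\iota)\nu$, where
$$b=\big(2\kappa\tau(1-2\vartheta),\ 2G\xi,\ 0,\ -\vartheta F-(1-\vartheta)F\circ\iota\big).$$
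The set $\partial_xp$ is convex and is unchanged by $\xi\mapsto-\xi$. Hence, $\nu$-a.e.,
$$b\in[-2\kappa\tau,2\kappa\tau]\times\{2G\xi\}\times\{0\}\times(-\partial_xp).$$
Apply Lemma 6(ii), divide the equations by $2\kappa\tau$, and concatenate as in the proof of part (a). This proves Theorem 2(b). ∎

## 6. Proof of Theorem 3

The passage from propagation to observability follows [BLR, Le]. We include the details.

By compactness of the set of geodesics, there is $\delta>0$ such that every geodesic of length $T-4\delta$ meets $\omega$. Put $I'=(\delta,T-\delta)$ and $I=(\delta/2,T-\delta/2)$. Write
$$v=\partial_tu=\sum_{\lambda\in\mathbb R}e^{it\lambda}v_\lambda,\qquad-\Delta_gv_\lambda=\lambda^2v_\lambda,\qquad N(v)^2=\sum\|v_\lambda\|^2.$$
Then $N(v)^2$ is comparable to the left side of (2).

**One frequency band.** We claim that for small $h$,
$$N(v)\le C\|v\|_{L^2(I'\times\omega)}\quad\text{if all frequencies of $v$ satisfy }h\lambda\in[\tfrac12,2].\tag{11}$$
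Otherwise there is a wave sequence whose measure $\mu$ vanishes over $I'\times\omega$. So does $\mu+\iota_*\mu$. The support of $\mu$ contains a point with $t=T/2$. Follow the curve of Theorem 2 from that point for $|s|\le T/2-2\delta$. Its time coordinate stays in $I'$, and its space coordinate meets $\omega$. This is a contradiction. Complex conjugation gives (11) for negative frequencies.

**Summation.** Choose a real $\chi\in C_c^\infty(\frac12,2)$ with $\sum_{j\in\mathbb Z}\chi(2^{-j}\lambda)^2=1$ for $\lambda>0$. Put $\Pi_j^\pm=\chi(\pm2^{-j}D_t)$. The kernel of $\Pi_j^\pm$ decays rapidly on the scale $2^{-j}$, and $\sup_t\|v(t)\|\le CN(v)$. So for large $j$, (11) gives
$$N(\Pi_j^\pm v)\le C\|\Pi_j^\pm(1_Iv)\|_{L^2(\mathbb R\times\omega)}+C2^{-j}N(v).$$
Square, sum over both signs and over $j\ge J$, and take $J$ large enough to absorb the last term. We get
$$N(v)^2\le C\|v\|^2_{L^2(I\times\omega)}+C\sum_{|\lambda|\le2^J}\|v_\lambda\|^2.\tag{12}$$

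**Low frequencies.** Let $\mathcal N$ be the space of those $v$ with $N(v)<\infty$ that vanish on $(0,T)\times\omega$. By (12), it is finite dimensional. Applying (12) to difference quotients in $t$ shows that $\partial_t\mathcal N\subset\mathcal N$.

If $\mathcal N\ne0$, it therefore contains some $e^{it\lambda}v_\lambda\neq0$. The eigenfunction $v_\lambda$ then vanishes on $\omega$. This contradicts unique continuation from open sets, which holds for Lipschitz metrics [AKS]. Hence $\mathcal N=0$.

If (2) failed, there would be $v_k$ with $N(v_k)=1$ and $v_k\to0$ in $L^2((0,T)\times\omega)$. Every weak limit lies in $\mathcal N$ and so is zero. The right side of (12) would then tend to zero, a contradiction. ∎

## 7. Proof of Theorem 4

We build a weave of beams of finite length, each of which ends inside a perpendicular beam. At each junction, an oscillation of the metric at the scale of the wavelength couples the two beams. The use of resonant coefficients is inspired by [CZ].

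### 7.1. The weave

Let $\mathbb T^2=(\mathbb R/4\mathbb Z)^2$. Choose real $\alpha,\beta\in C^\infty(\mathbb R/4\mathbb Z)$ such that

- $\alpha=1$ on $[0,3]$, and $\operatorname{supp}\alpha\subset[-0.1,\,3.1]$;
- $\beta=1$ on $[-0.1,\,0.1]$, and $\operatorname{supp}\beta\subset[-0.2,\,0.2]$.

With sums over $j\in\mathbb Z/4\mathbb Z$, define
$$A=\sum_j\alpha(x-j)\beta(y-j),\qquad B=\sum_j\beta(x-j)\alpha(y-j+1),\qquad K=\operatorname{supp}A\cup\operatorname{supp}B.$$

The support of $A_x$ lies in the rectangles $[-0.1,0.1]\times[-0.2,0.2]$ translated to the points $(j,j)$ and $(j-1,j)$. On these rectangles $B$ equals $\alpha(y-j+1)=1$ and $\alpha(y-j+2)=1$ respectively. Similarly, the support of $B_y$ lies in the rectangles $[-0.2,0.2]\times[-0.1,0.1]$ translated to $(j,j-1)$ and $(j,j+2)$, on which $A=1$. Thus
$$BA_x=A_x,\qquad AB_y=B_y.\tag{13}$$

**The set $K$ contains no complete straight line.** It lies in the union of $\{\operatorname{dist}(x,\mathbb Z)\le0.2\}$ and $\{\operatorname{dist}(y,\mathbb Z)\le0.2\}$. A line not parallel to an axis spends asymptotic proportion $0.4$ of its time in each of these sets, so it leaves $K$.

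A horizontal line at height $y$ passes through $(j-\frac12,y)\notin K$, where $j$ is a nearest integer to $y$. A vertical line at abscissa $x$ passes through $(x,j-\frac32)\notin K$, where $j$ is a nearest integer to $x$.

### 7.2. A planar quasimode

Let $4/h\in2\pi\mathbb N$, and put $X=x/h$, $Y=y/h$. Define
$$W_h=4A_x\sin X\cos Y+4B_y\cos X\sin Y,\qquad v=A\cos X+B\cos Y,$$
$$L_h=h^2\big(\partial_x^2+\partial_y^2+\nabla(hW_h)\cdot\nabla\big)+1 .$$
All error terms below are uniform on $\mathbb T^2$. First,
$$h^2(\partial_x^2+\partial_y^2)v+v=-2h(A_x\sin X+B_y\sin Y)+O(h^2).$$
Next, up to $O(h)$, the expression $h\nabla(hW_h)\cdot\nabla v$ equals
$$-4A\sin X\,(A_x\cos X\cos Y-B_y\sin X\sin Y)-4B\sin Y\,(B_y\cos X\cos Y-A_x\sin X\sin Y).$$
By (13) and the double angle formulas, this is $2(A_x\sin X+B_y\sin Y)-2S$, where
$$S=AA_x\sin2X\cos Y+B_y\cos2X\sin Y+A_x\sin X\cos2Y+BB_y\cos X\sin2Y .$$
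The resonant terms cancel, leaving $L_hv=-2hS+O(h^2)$.

Every oscillation in $S$ has frequency of length $\sqrt5/h$, so $L_hS=-4S+O(h)$. Hence $v_h=v-\frac h2S$ satisfies
$$L_hv_h=O(h^2),\qquad\operatorname{supp}v_h\subset K,\qquad\|v_h\|^2_{L^2}\to\tfrac12\int(A^2+B^2)>0.\tag{14}$$

### 7.3. One metric for all scales

We place the different scales in disjoint layers. For $k\ge1$ set
$$z_k=2^{-k},\qquad\delta_k=2^{-k}/10,\qquad h_k=\tfrac2\pi\,2^{-2^k}.$$
Take $\psi\in C_c^\infty(-2,2)$ equal to 1 on $[-1,1]$. On $\mathbb T^2\times(-2,2)^{d-2}$, with coordinates $(x,y,z,z')$ and $z'\in\mathbb R^{d-3}$, define
$$g=dx^2+dy^2+\kappa^2dz^2+|dz'|^2,\qquad\log\kappa=\sum_kh_kW_{h_k}(x,y)\,\psi\Big(\frac{z-z_k}{\delta_k}\Big).$$
The summands have disjoint supports and uniformly bounded gradients, so $g$ is Lipschitz. It is smooth for $z\ne0$. Since $\log\kappa=O(z^2)$, it is also differentiable on $\{z=0\}$.

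The model manifold is diffeomorphic to a tubular neighbourhood of a torus in $\mathbb R^3\subset\mathbb R^d$. It therefore embeds as an open subset of $M$. Using a partition of unity and any smooth metric on $M$, extend $g$ to $M$ without changing it near $\mathbb T^2\times[-1,1]^{d-2}$. Set
$$\omega=M\setminus\big(K\times[-1,1]^{d-2}\big).$$

**GCC holds for some $T$.** Otherwise, compactness gives a geodesic that avoids $\omega$ for all positive times. Let $\zeta$ be dual to $z$, and let $\xi'$ be dual to $(x,y,z')$. The Hamiltonian is $\frac12(|\xi'|^2+\kappa^{-2}\zeta^2)$, so
$$(\dot x,\dot y,\dot z')=\xi',\qquad\dot z=\kappa^{-2}\zeta,\qquad|\dot\xi'|+|\dot\zeta|\le C\zeta^2 .$$
By Gronwall's lemma, $\zeta$ does not change sign. Since $z$ is bounded, $\int_0^\infty|\zeta|<\infty$, and hence $\int_0^\infty\zeta^2<\infty$. Therefore $\zeta\to0$ and $\xi'$ converges to a unit vector. Its $z'$-component is zero, because $z'$ is bounded. A subsequence of time translates of $(x,y)$ then converges to a complete line in $K$, which is impossible.

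**Observability fails.** Fix $0\neq\chi\in C_c^\infty((-1,1)^{d-2})$, and put
$$\phi_k=\delta_k^{-1/2}\,v_{h_k}(x,y)\,\chi\Big(\frac{z-z_k}{\delta_k},z'\Big),\qquad\lambda_k=1/h_k.$$
These functions vanish on $\omega$, and their norms tend to a positive constant. Near $\operatorname{supp}\phi_k$ we have $\kappa=\exp(h_kW_{h_k})$, which is independent of $z$ and $z'$. There
$$h_k^2\Delta_g+1=L_{h_k}+h_k^2(\kappa^{-2}\partial_z^2+\Delta_{z'}).$$
By (14),
$$\|(\Delta_g+\lambda_k^2)\phi_k\|\le C\delta_k^{-2}\le C\log^2\lambda_k.$$

Normalize $\phi_k$, and let $u_k$ solve the wave equation with the same Cauchy data as $\lambda_k^{-1}e^{it\lambda_k}\phi_k$. The left side of (2) is at least 1. By Duhamel's formula, the difference of these two functions has energy norm at most $C|t|\lambda_k^{-1}\log^2\lambda_k$. So for every fixed observation time, the right side of (2) tends to zero. ∎

## 8. Proof of Theorem 5

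We may choose a representative $(u_\varepsilon)$ that solves the wave equation of $g_\varepsilon$ exactly. Indeed, its difference from the exact solution with the same Cauchy data solves an equation with negligible source and zero data. Apply powers of $\Delta_{g_\varepsilon}$ and the energy estimate. Elliptic estimates, whose constants grow polynomially in $1/\varepsilon$, then show that the difference is negligible.

With $\chi$ as in Section 6 and $h\in\{2^{-j}:j\ge0\}$, put
$$u^\pm_{\varepsilon,h}=\chi(\pm hD_t)u_\varepsilon,\qquad n(\varepsilon,h)=\max_\pm\|u^\pm_{\varepsilon,h}(0)\|_{L^2(g_\varepsilon)} .$$
Since the data are moderate, there is $N_0$ such that $n(\varepsilon,h)\le\varepsilon^{-N_0}$ and $\|u_\varepsilon(t)\|\le\langle t\rangle\varepsilon^{-N_0}$ for small $\varepsilon$.

**A lower bound.** Suppose there were a single $N$ with $\sup_hh^{-l}n(\varepsilon,h)=O(\varepsilon^{-N})$ for every $l$. Then all the functions $\partial_t^i\Delta_{g_\varepsilon}^ju_\varepsilon$ would be bounded in $L^2(M)$ by one fixed power of $1/\varepsilon$, locally uniformly in $t$. Where $g$ is smooth, interior elliptic estimates are uniform in $\varepsilon$. So $u$ would be $\mathcal G^\infty$ there, contrary to the hypothesis.

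Hence for each $k>N_0$ there is $l_k$ such that, for arbitrarily small $\varepsilon$, some $h$ satisfies
$$n(\varepsilon,h)\ge h^{l_k}\varepsilon^{-k}.\tag{15}$$
For fixed $k$ these values of $h$ tend to zero with $\varepsilon$, because $h^{l_k}\le\varepsilon^{k-N_0}$.

**An upper bound off the wave front set.** Consider a nonzero covector outside $\mathrm{WF_g}(u)$. By the definition of $\mathrm{WF_g}$, there are cutoffs $\varphi$ and $q$, with $\varphi q\ne0$ at that covector, and an exponent $N$, such that for every $l$ and all small $\varepsilon$,
$$\|q(hD)(\varphi u_\varepsilon)\|\le C_lh^l\varepsilon^{-N}.$$
Let $a$ be a test symbol supported in $\{\varphi q\neq0\}$. The semiclassical elliptic parametrix [Z] writes $\operatorname{Op}(a)\chi(\pm hD_t)$ as a uniformly bounded operator times $q(hD)\varphi$, plus a remainder that is $O(h^\infty)$ on polynomially weighted $L^2$ spaces.

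We thus obtain countably many symbols $a_i$, whose nonvanishing sets cover all nonzero covectors outside $\mathrm{WF_g}(u)$, with
$$\|\operatorname{Op}(a_i)u^\pm_{\varepsilon,h}\|\le C_{i,l}h^l\varepsilon^{-N_i}\qquad\text{for all }h\text{ and all }\varepsilon\le\varepsilon_{i,l}.\tag{16}$$

**Conclusion.** Choose $\varepsilon_k,h_k\le1/k$ satisfying (15). Take $\varepsilon_k$ so small that $\varepsilon_k\le\varepsilon_{i,l_k}$ and $C_{i,l_k}\varepsilon_k\le1/k$ for all $i\le k$. Along a subsequence the maximizing sign is constant, and by time reversal we may assume it is $+$. Then
$$u^+_{\varepsilon_k,h_k}\big/n(\varepsilon_k,h_k)$$
is a wave sequence for the metrics $g_{\varepsilon_k}$.

By (15) and (16), each $\operatorname{Op}(a_i)$ maps this sequence to one tending to zero. Any of its semiclassical measures is therefore supported in $\mathrm{WF_g}(u)$, and is nonzero. By Theorem 2(a), the support contains a complete null bicharacteristic.

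Under GCC this bicharacteristic passes over $(0,T)\times\omega$, which proves the last assertion. ∎
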